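# The homogenization length of planar random resistor networks via duality of resistances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the triangular lattice with i.i.d. conductivities of arbitrary law and contrast. We find the scale at which the conductance of a box becomes deterministic, and the effective conductivity, up to subpolynomial factors and uniformly in the law. Among laws of contrast $\Pi$, the largest such scale is $\Pi^{1/(2\beta)+o(1)}$, where $\beta$ is the resistance exponent of critical percolation. For exponential disorder of strength $b$ it is $b^{4/3+o(1)}$, as predicted by Shklovskii and Efros. The conductivity is given by McLachlan's empirical effective-medium equation. The proof combines planar duality, a Russo–Seymour–Welsh estimate for resistances and near-critical percolation.

## Introduction

**Homogenization in high contrast.** A large sample of a random conductor behaves like a uniform one. It is hard to say how large the sample must be when the *contrast* $\Pi$, the ratio of the extreme local conductivities, is big. For general coefficient fields with a finite range of dependence, Armstrong and Kuusi [AK] bounded this length by $\exp(C\log^2(1+\Pi))$. Armstrong, Kuusi and Loher [AKL] recently obtained a polynomial bound. There remains the problem of finding the true length, for a given medium and in the worst case. We solve it, at the level of exponents, for the conductance of a box in an i.i.d. planar network.

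**Predictions from percolation.** Physicists expect the answer to come from percolation. A power law for critical two-phase mixtures follows from the scaling theory of Efros–Shklovskii [ES] and Straley [St]. For conductivities $e^{-bV}$ with $b$ large, critical path analysis [AHL] leads in the plane to a length $b^{4/3}$ [SE], and to a conductivity with no polynomial prefactor [LD]. The exponential rate was justified by Golden and Kozlov [GK]. For the conductivity of mixtures, McLachlan [Mc] proposed on empirical grounds to insert a fractional power in Bruggeman's effective-medium equation. On the rigorous side, Đanković, Markering, Miller and Yuan [DMMY] proved that resistances in critical clusters of size $n$, with unit conductances, are of order $n^{\beta+o(1)}$. One has $\beta\in[3/4,4/3]$, and numerically $\beta\approx0.97$.

**The model.** Give the sites of the triangular lattice i.i.d. weights $w_v$, whose law $\mu$ has compact support in $(0,\infty)$. The edge $uv$ has conductance $2w_uw_v/(w_u+w_v)$. Let $G_n$ be the effective conductance between the left and right sides of the rhombus $\Lambda_n=\{0,\dots,n\}^2$, and let $\bar G_n$ be its lower median. By classical homogenization [Ko, Kü], $G_n$ converges in probability to a constant $\sigma$, the *effective conductivity*. The *homogenization length* $n_*(\mu)$ is the least $n_0$ such that
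$$\mathbb P\big(|G_n/\bar G_n-1|\le 1/10\big)\ge 9/10\qquad\text{for all }n\ge n_0 .$$

**The length and the conductivity.** Put $\alpha=3/(4\beta)$, and define $g>0$ and $\xi\ge1$ by
$$\mathbb E\left[\frac{w^\alpha-g^\alpha}{w^\alpha+g^\alpha}\right]=0,\qquad \xi=\mathbb E\left[\min\Big(\frac wg,\frac gw\Big)^{\alpha}\right]^{-4/3}.$$
The first equation is McLachlan's, written for a general law.

**Theorem 1.** *There is an absolute constant $A$, and for each $\varepsilon\in(0,1)$ a constant $C_\varepsilon$, such that the following holds for every $\mu$.*

1. *We have $C_\varepsilon^{-1}\xi^{-\varepsilon}\le\sigma/g\le C_\varepsilon\xi^\varepsilon$.*
2. *If $n\ge C_\varepsilon\xi^{1+\varepsilon}$, then $\sigma/A\le\bar G_n\le A\sigma$ and $\mathbb P(|G_n/\bar G_n-1|>\varepsilon)\le\varepsilon$.*
3. *If $\xi\ge C_\varepsilon$ and $1\le n\le\xi^{1-\varepsilon}$, then each of the events $\{G_n\ge\xi^{\varepsilon/4}\sigma\}$ and $\{G_n\le\xi^{-\varepsilon/4}\sigma\}$ has probability at least $1/2-\varepsilon$.*

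*In particular, $n_*(\mu)=\xi^{1+o(1)}$ uniformly as $\xi\to\infty$.*

**Corollary 2.** *(a) The supremum of $n_*(\mu)$ over all laws on $[1,\Pi]$ is $\Pi^{1/(2\beta)+o(1)}$. The uniform law on $\{1,\Pi\}$ attains this exponent.*

*(b) Let $V$ be bounded, with a density that is continuous and positive at its median $v_0$. If $w=e^{-bV}$ and $b\to\infty$, then $n_*=b^{4/3+o(1)}$ and $\sigma=e^{-bv_0}b^{o(1)}$.*

The results of [AK, AKL] cover much more general media and a stronger notion of homogenization. In our setting we obtain matching upper and lower bounds for every law. To our knowledge, these are new even in the two examples above.

**Ingredients of the proof of Theorem 1.** Our starting point is the argument of Budzinski and Lehéricy [BL] for the recurrence of the Uniform Infinite Half-Plane Map. There, self-duality produces a resistive block with positive probability, and such blocks are collected over many scales. A single law $\mu$ is rarely self-dual in the sense of Dykhne [Dy]. However, the inversion $w\mapsto1/w$ inverts $g$ and preserves $\xi$, so the statement of the theorem is self-dual. We use duality in two steps.

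- It turns the potential on the poorly conducting clusters into a family of conducting paths. This bounds resistances at scale $\xi$ up to a factor $\xi^{o(1)}$. The same bound for $1/w$ gives the opposite inequality.
- As long as the two bounds are far apart, either one of them improves or duality produces resistive annuli at many scales. This brings their ratio down to a constant.

**Related ideas.** Russo–Seymour–Welsh (RSW) estimates for resistances appear in the work of Biskup, Ding and Goswami [BDG]. Ours uses the straight runs of Aizenman and Burchard [AB]. Following a pair of dual bounds through the scales is also the strategy of [AK]. The stability of coarse connections in the critical window goes back to Kesten [Ke] and Garban–Pete–Schramm [GPS].

**Structure of the paper.** Section 1 contains definitions and the results we quote. Section 2 carries out the second step above. Section 3 estimates resistances in near-critical clusters, and Section 4 proves Theorem 1. Section 5 supplies a concentration estimate and can be read right after Section 2. Section 6 lists some questions.

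## 1. Definitions and known results

### 1.1 Extremal length and duality

We write the lattice as $\mathbb Z^2$, with $x$ adjacent to $x\pm(1,0)$, $x\pm(0,1)$ and $x\pm(1,-1)$. Distances refer to the sup norm, except that "Euclidean" refers to the equilateral embedding. Paths are self-avoiding and are identified with their sets of sites. Constants never depend on $\mu$.

A *metric* is a function $m\ge0$ on the sites. Put $m(\gamma)=\sum_{v\in\gamma}m(v)$ and $\|m\|_w^2=\sum_vw_vm(v)^2$. A metric is *admissible* for a family $\Gamma$ if $m(\gamma)\ge1$ for all $\gamma\in\Gamma$. The modulus $\operatorname{Mod}_w(\Gamma)$ is the minimum of $\|m\|_w^2$ over admissible metrics, and a minimizer is called *extremal*. The modulus is increasing in $w$ and subadditive in $\Gamma$. We drop the index when $w\equiv1$.

The resistance $R_w(\Gamma)=1/\operatorname{Mod}_w(\Gamma)$ is the least $R$ such that every metric gives some $\gamma\in\Gamma$ a length at most $\sqrt R\,\|m\|_w$. Hence, if $\bigcup_i\gamma_i$ contains a member of $\Gamma$ for every choice of $\gamma_i\in\Gamma_i$, then
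$$\sqrt{R_w(\Gamma)}\le\sum_i\sqrt{R_w(\Gamma_i)}.\tag{1}$$
Let $\Gamma$ consist of the paths between two disjoint sets in a subgraph, and let $G$ be the corresponding effective conductance. Then
$$\tfrac16\operatorname{Mod}_w(\Gamma)\le G\le24\operatorname{Mod}_w(\Gamma).\tag{2}$$
Indeed, $G$ is the analogous minimum for lengths on edges [Du]. In one direction, give $uv$ the length $m(u)+m(v)$. In the other, assign the length of each edge to its endpoint of smaller weight.

Let $A(x,s)=\{v:s\le|v-x|\le2s\}$. A *crossing* of this annulus is a path in it from a neighbour of the hole to a neighbour of the outside. The next lemma is classical; see [Sc] for unit weights.

**Lemma 3.** *Let $\Gamma,\Gamma^*$ be the left-right and top-bottom crossings of a parallelogram, or the crossings and surrounding circuits of an annulus. Then $\operatorname{Mod}_w(\Gamma)\operatorname{Mod}_{1/w}(\Gamma^*)=1$.*

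*Proof.* In a triangulation, a set meets all members of $\Gamma$ if and only if it contains a member of $\Gamma^*$. Let $m$ be extremal for $\Gamma$. For $\gamma^*\in\Gamma^*$ the indicator of $\gamma^*$ is admissible, so first-order optimality gives $\sum_{v\in\gamma^*}w_vm(v)\ge\|m\|_w^2$. Thus $wm/\|m\|_w^2$ is admissible for $\Gamma^*$, and the product is at most $1$.

Now let $d(v)$ be the least $m$-length of a path from the starting side to $v$. For $0<t<1$, the set
$$S_t=\{v:\ d(v)-m(v)<t\le d(v)\}\tag{3}$$
meets every member of $\Gamma$, at its first site with $d\ge t$. So $m^*(S_t)\ge1$ for every $m^*$ admissible for $\Gamma^*$. Integrating in $t$ gives $1\le\sum_vm(v)m^*(v)\le\|m\|_w\|m^*\|_{1/w}$. ∎

We write $\operatorname{cap}_w(x,s)$ for the modulus of the crossings of $A(x,s)$. By Lemma 3, $\operatorname{cap}_{1/w}(x,s)$ is the resistance $R_w$ of the surrounding circuits.

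### 1.2 Percolation

Let $(U_v)$ be i.i.d. uniform labels in $(0,1)$. A site is *$p$-open* if $U_v\le p$, and *$p$-closed* otherwise. Let $L(p)\ge1$ be the characteristic length. The following facts are standard [Ke, SW, No, We].

**(P1)** We have $L(p)=|p-1/2|^{-4/3+o(1)}$ as $p\to1/2$, and $L$ is bounded outside any neighbourhood of $1/2$. For $p>1/2$, a parallelogram of width $k$ and length at most $10k$ has a lengthwise $p$-open crossing with probability at least $1-Ce^{-ck/L(p)}$.

**(P2)** Let $d\le n\le L(p)$. Four alternating arms from a site to distance $d$ have probability at most $C_\varepsilon d^{-5/4+\varepsilon}$. A half-annulus with radii $d$ and $n$ has both an open and a closed crossing with probability at most $Cd/n$. The annulus $A(0,n)$ has an open crossing with probability at most $1-c$.

Our other input is Theorem 1.1 and Corollary 1.2 of [DMMY]. The bounds on $\beta$ are due to Miller and Yuan and are recalled there.

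**(P3)** There are $\beta\in[3/4,4/3]$ and $q_n=n^{\beta+o(1)}$ with the following property. At $p=1/2$, order the open and closed clusters of $\Lambda_n$ by decreasing Euclidean diameter. Equip the $j$-th one with its effective resistance metric divided by $q_n$, and with the map $x\mapsto x/n$. For each $j$, this converges in law, in the Gromov–Hausdorff-function topology, to a compact metric space with a continuous map to the plane.

## 2. Reducing the contrast by duality

Let $\delta_0$ be the absolute constant fixed in Lemma 5. We call $\lambda$ a *bound for $w$ at scale $s$* if $\mathbb P(\operatorname{cap}_w(0,s)>\lambda)\le\delta_0$. This section proves that any pair of dual bounds can be made sharp at a polynomial cost.

**Proposition 4.** *Let $\lambda$ and $\lambda^*$ be bounds for $w$ and $1/w$ at scale $s$. Then $c/\lambda^*\le\sigma\le C\lambda$. Moreover, $C\sigma$ and $C/\sigma$ are bounds for $w$ and $1/w$ at some scale $s_1\le s(2+\lambda\lambda^*)^C$.*

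We need two lemmas. The first is a standard Peierls argument, and the second is our RSW estimate.

**Lemma 5.** *There are $\delta_0,c,C_0>0$ such that the following holds. Let $\lambda$ be a bound for $w$ at scale $s$, and let $n\ge s$. With probability at least $1-C_0e^{-cn/s}$, the paths in $[-2n,2n]^2$ of diameter at least $n$ have modulus at most $C_0\lambda$.*

*Proof.* We may assume $n\ge10s$. Call $x\in s\mathbb Z^2\cap[-3n,3n]^2$ good if $\operatorname{cap}_w(x,s)\le\lambda$, and let $m_x$ be the extremal metric. A path of diameter at least $n$ crosses the annuli of $k=\lfloor n/s\rfloor$ points that form a $*$-connected path in $s\mathbb Z^2$. There are at most $Ck^28^k$ such coarse paths.

Distinct points congruent modulo $5s$ have disjoint annuli. So the probability that at least half of the points of a given coarse path are bad is at most $2^k\delta_0^{k/50}$. For small $\delta_0$, outside an event of probability $Ce^{-ck}$, the metric $\frac2k\sum_{x\text{ good}}m_x$ is therefore admissible. Its squared norm is at most $C\lambda$. ∎

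In particular, $C_0\lambda$ is a bound at every scale $n\ge Cs$. In the setting of Proposition 4, Lemma 3 and (2) also give
$$\mathbb P\big(c/\lambda^*\le G_n\le C\lambda\big)\ge1-Ce^{-cn/s}.\tag{4}$$

We will use one construction twice. Suppose that a region is covered by the holes of annuli $A(x_j,s_j)$, with extremal metrics $m_j$, and put $m=\max_js_jm_j$. If a path $\gamma$ in the region has its endpoints at distance $D$, then
$$m(\gamma)\ge D/3-\max_js_j,\qquad \|m\|_w^2\le\sum_js_j^2\operatorname{cap}_w(x_j,s_j).\tag{5}$$
To see this, follow $\gamma$ from a hole until it leaves the corresponding annulus. This moves by at most $3s_j$ and costs at least $s_j$. Then repeat.

**Lemma 6.** *For each $a\in(0,1)$ there are $K_1,A_1,\delta_1>0$ such that the following holds. If $\lambda$ is a bound for $w$ at scale $s$, and $a\lambda$ is not a bound at a scale $n\ge K_1s$, then*
$$\mathbb P\big(\operatorname{cap}_{1/w}(0,n)\le A_1/\lambda\big)\ge\delta_1.$$

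*Proof.* In this proof distances are Euclidean. Fix a large integer $j$ and put $\eta=100^{-j}/300$. A path from $u$ to $v$ is *straight* if $\eta n\le|u-v|\le n/100$ and it stays within $|u-v|/100$ of the segment $[u,v]$.

Consider a crossing of $A(0,n)$ with no straight subpath, and stop it when it first reaches distance $n/300$ from its starting point. Each of its subpaths with endpoints $u,v$ at distance at least $\eta n$ contains a site $z$ such that
$$\min(|u-z|,|z-v|)\ge|u-v|/100,\qquad|u-z|+|z-v|\ge(1+10^{-4})|u-v|.$$
After $j$ rounds of subdivision we obtain $2^j$ pieces. Their displacements are at least $\eta n$ each, and sum to at least $(1+10^{-4})^jn/300$.

Put $s'=\lfloor\eta n/100\rfloor$. If $K_1$ is large, Lemma 5 shows that, with probability at least $1-\delta_0/2$, we have $\operatorname{cap}_w(x,s')\le C_0\lambda$ for all $x\in s'\mathbb Z^2\cap[-3n,3n]^2$. On this event, apply (5) to each piece. The crossings with no straight subpath then have modulus at most $C(1+10^{-4})^{-2j}\lambda$. We choose $j$ so that this is at most $a\lambda/2$. Thus, with probability at least $\delta_0/2$, the straight paths in $A(0,n)$ have modulus at least $a\lambda/2$.

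Every straight path crosses lengthwise one of a fixed list of $k=k(\eta)$ Euclidean rectangles, of aspect ratio $20$ and of length between $\eta n/2$ and $n/100$. So for one rectangle $S$, of length $h$ say, the lengthwise crossings have modulus at least $a\lambda/(2k)$ with probability at least $\delta_0/(2k)$. The same is true for the lattice translates of $S$ and of its rotation by $\pi/3$.

Take the rhombic grid of mesh $h/3$ generated by these two directions. Centre a copy on each grid edge, parallel to it, up to an error $O(1)$. If two non-parallel edges share a vertex, any lengthwise crossings of their copies meet. Now take a grid cycle that follows the middle of $A(0,n)$, together with all edges incident to it. There are $O(1/\eta)$ such edges, and any choice of crossings of their copies contains a surrounding circuit in $A(0,n)$. We conclude by the Harris inequality, (1) and Lemma 3. ∎

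*Proof of Proposition 4.* The first assertion follows from (4). For the second, we show that if $\lambda\lambda^*$ exceeds an absolute constant $A_0$, then the product of the bounds can be halved by multiplying the scale by an absolute constant. Iterating gives bounds with product at most $A_0$. By the first assertion, these are at most $C\sigma$ and $C/\sigma$.

Take $a=1/(2C_0^2)$ in Lemma 6. Put $n_i=2\cdot8^iKs$ for $0\le i\le k$, and $n=Kn_k$. We choose first $k$ large and then $K\ge K_1$ large. By Lemma 5, $C_0\lambda$ and $C_0\lambda^*$ are bounds at scale $n$. If $a\lambda^*$ is a bound for $1/w$ at some scale $n_i$, then $C_0a\lambda^*$ is a bound at scale $n$, and we are done. Otherwise, Lemma 6 applied to $1/w$ gives
$$\mathbb P\big(\operatorname{cap}_w(x,n_i)\le A_1/\lambda^*\big)\ge\delta_1\qquad\text{for all }i,x.$$

The *cells* of level $i$ are the sets $x+[0,n_i/2)^2$ with $x\in(n_i/2)\mathbb Z^2$. Such a cell is *weak* if the above event occurs. Nested cells have disjoint annuli. Hence a cell of level $0$ lies in no weak cell with probability at most $(1-\delta_1)^k$.

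Cover $A(0,n)$ by the maximal weak cells and the remaining cells of level $0$. These cells are disjoint. With probability at least $1-\delta_0$, the remaining cells have total area at most $C(1-\delta_1)^kn^2$, by Markov's inequality, and all have capacity at most $C_0\lambda$, by Lemma 5. Then (5) gives
$$\operatorname{cap}_w(0,n)\le CA_1/\lambda^*+C(1-\delta_1)^k\lambda .$$
For $k$ and $A_0$ large, this is at most $\lambda/(2C_0)$, so the product is halved. ∎

## 3. Resistance estimates in the critical window

In Sections 3 and 4, all parameters may depend on a number $N\to\infty$, and lengths are at most $N^2$. We write $X\prec Y$ if, for all $\varepsilon,k>0$, we have $\mathbb P(X>N^\varepsilon Y)\le N^{-k}$ for large $N$. Since the dependence on $N$ is arbitrary, such estimates are uniform in the parameters. They also hold simultaneously for polynomially many boxes.

A *box* of side $s$ is a translate $B$ of $\Lambda_s$. Its *$p$-clusters* are the components of the set of $p$-open sites of $B$. A subset of $B$ is *large* if its diameter is at least $s/100$. We use the following quantities.

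- $D_p^w(B)$ is the maximum, over $u,v$ in the same $p$-cluster, of the resistance $R_w$ of the $p$-open paths from $u$ to $v$ in $B$. It is written $D_p(B)$ when $w\equiv1$.
- $M_p(B)$ is the modulus, for unit weights, of the large $p$-open paths.
- $H_p(B)$ is the number of large $p$-clusters.
- For $p\le p'$ and $u,v$ in the same $p'$-cluster, $J(u,v)$ is the least number of $p$-closed sites on a $p'$-open path from $u$ to $v$ in $B$. Its maximum is $J_{p,p'}(B)$.

**Proposition 7.** *If $p\le p'$ and $|p-\frac12|+|p'-\frac12|\prec s^{-3/4}$, then*
$$D_p(\Lambda_s)\prec s^\beta,\qquad M_p(\Lambda_s)\prec s^{-\beta},\qquad H_p(\Lambda_s)\prec1,\qquad J_{p,p'}(\Lambda_s)\prec1 .$$
*By symmetry, the first three estimates also hold for closed sites.*

Until the last step of the proof, we take $N=n$, fix $\delta\in(0,1)$, and work in the smaller window
$$I_\delta(n)=\{p:|p-\tfrac12|\le n^{-3/4-\delta}\}.$$
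There $n\le L(p)$ for large $n$. By (P2) and the BK inequality, the number of clusters of diameter at least $cn$ has an exponential tail. In particular, $H_p(\Lambda_n)\prec1$.

### 3.1 From tightness to moments

Let $s\ge100$, and let $\Lambda$ be a parallelogram with sides at least $s$. We fix a *grid* $\mathcal B(\Lambda,s)$ of boxes of side $s$ inside $\Lambda$, each meeting boundedly many others, with the following property: each $x\in\Lambda$ has a grid box $b_s(x)$ containing all sites of $\Lambda$ within distance $s/4$ of $x$. It suffices to space the boxes by $\lfloor s/2\rfloor$ and to add a last row and column.

A cluster of $\Lambda$ is either contained in one grid box, or is a union of large clusters of grid boxes. Indeed, in the second case the cluster of each of its sites $x$ in $b_s(x)$ is large.

The *$m$-diameter* of a connected set is the maximum, over pairs of its sites, of the least $m$-length of a path joining them in the set. The $m$-diameter of a connected union is at most the sum of the $m$-diameters of its parts. For a cluster $F$ of $B$, it is at most $\sqrt{D^w_p(B)}\,\|m\mathbf 1_F\|_w$.

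Let $X_p(B)$ be the sum, over the large clusters of $B$, of the square root of the largest unit-weight resistance between two sites of the cluster. Let $Z_p(B)$ count the sites $y\in B$ adjacent to two distinct large clusters of $B\setminus\{y\}$. Each of the three quantities $Y=X_p$, $Y=Z_p$ and $Y=(\text{side})^2M_p$ satisfies
$$Y(\Lambda_n)\le C\sum_{b\in\mathcal B(\Lambda_n,s)}Y(b),\qquad100\le s\le n/100.\tag{6}$$
For $X_p$ this follows from the remarks above. A site $y$ counted by $Z_p(\Lambda_n)$ is counted by $Z_p(b_s(y))$. For $M_p$, take the maximum of the extremal metrics of the grid boxes, and note that a large path of $\Lambda_n$ contains $cn/s$ disjoint large paths of grid boxes.

**Lemma 8.** *Let $Y$ be one of these quantities, and let $a>0$. Suppose that $\mathbb P(Y(\Lambda_n)>n^a)\to0$, either at $p=1/2$ or uniformly in $p\in I_\delta(n)$. Then, for the same $p$ and every $k$, we have $\|Y(\Lambda_n)\|_{L^k}\le C_kn^a$. If $Y=X_p$, then also $D_p(\Lambda_n)\prec n^{2a}$.*

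*Proof.* We may assume $k>\max(2,4/a)$. Put $s=\lfloor n/K\rfloor$. In (6), bound $Y(b)$ by $s^a+Y(b)\mathbf 1_{Y(b)>s^a}$. Split the grid into boundedly many families of disjoint boxes. The Rosenthal and Cauchy–Schwarz inequalities give
$$\|Y(\Lambda_n)\|_{L^k}\le CK^2s^a+C_k\Big(K^2\,\mathbb P(Y(\Lambda_s)>s^a)^{1/2}+K^{2/k}\Big)\|Y(\Lambda_s)\|_{L^k}.$$
For $K$ large and then $n$ large, the coefficient of the last norm is at most $K^a/2$. Since $I_\delta(n)\subset I_\delta(s)$, the moment bound follows by induction.

Finally, a cluster of diameter $d\ge1$ is a large cluster of a sub-box of side $d$. A union bound over sub-boxes gives the last claim. ∎

**Lemma 9.** *We have $D_{1/2}(\Lambda_n)\prec n^\beta$ and $M_{1/2}(\Lambda_n)\prec n^{-\beta}$. For $p\in I_\delta(n)$, we have $\|Z_p(\Lambda_n)\|_{L^k}\le n^{3/4+o(1)}$ for every $k$.*

Strong tail bounds at criticality are also proved in [DMMY]. We derive the form we need from (P3).

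*Proof.* By Lemma 8, it is enough to prove bounds in probability. By (P3), with probability close to $1$ when $K$ and then $K'$ are large, the following holds at $p=1/2$. There are at most $K$ large clusters. In each of them, resistances are at most $Kq_n$, and sites at distance at least $n/100$ are at resistance at least $q_n/K$. Each of them is covered by $K'$ resistance balls of radius $q_n/(100K)$. By (2), this bounds $X_{1/2}$.

A large open path joins two balls whose centres are at resistance at least $q_n/(2K)$. The unit potential between these centres has energy at most $2K/q_n$. On each ball, it therefore differs from its value at the centre by less than $1/7$. So the paths between the two balls have modulus at most $CK/q_n$. Summing over pairs of balls bounds $M_{1/2}$.

Now let $y$ be counted by $Z_p(\Lambda_n)$, at distance $d$ from the complement of $\Lambda_n$. Then $y$ has four alternating arms to distance $cd$. If $d\le n/2000$, its two open arms also cross the half-annulus of radii $3d$ and $n/400$ around the nearest boundary site, and a closed crossing separates them. By (P2) and independence,
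$$\mathbb EZ_p(\Lambda_n)\le C_\varepsilon\sum_{d\le n}n\cdot d^{-5/4+\varepsilon}\cdot\frac dn\le C_\varepsilon n^{3/4+\varepsilon}.\qquad∎$$

### 3.2 Changing the parameter

**Lemma 10.** *Let $p\le p'$ belong to $I_\delta(n)$. Choose $u,v\in\Lambda_n$ as a function of the set of $p'$-open sites, and set $J(u,v)=0$ if they are not in the same $p'$-cluster. Then $\mathbb P(J(u,v)\ge k)\le C_{k,\delta}\,n^{-k\delta/2}$ for each $k\ge1$. In particular, $J_{p,p'}(\Lambda_n)\prec1$.*

*Proof.* Call a configuration *regular* if, for each connected pair in $\Lambda_n$, at most $n^{3/4+\delta/2}$ sites lie on all open paths joining it. Consider such a site $y$, whose distance to the pair is in $[d,2d)$ with $d\ge100$. It is counted by $Z_t(b_d(y))$, where $t$ is the percolation parameter. Only boundedly many boxes are involved for each dyadic $d$. By Lemma 9, for $t\in I_\delta(n)$, regularity fails with probability smaller than any power of $n$.

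Now decrease $t$ from $p'$ to $p$, so that each open site closes at rate $1/t$. We maintain a list of connected pairs, initially $(u,v)$. When a closing site disconnects a listed pair, take an open path that joined the pair just before, and remove that site. Replace the pair by the pairs of endpoints of the at most two remaining pieces. By concatenation, $J(u,v)$ is at most the number of these splittings.

The listed pairs lie in distinct clusters, so only one splits at a time. Before the $k$-th splitting there are at most $k$ pairs. In regular configurations, splittings thus occur at rate at most $Ckn^{3/4+\delta/2}$. The total time is at most $2n^{-3/4-\delta}$. The expected number of closings in irregular configurations is smaller than any power of $n$. This gives the tail bound, and a union bound over pairs gives the last claim. ∎

The *nerve* of $\Lambda_n$ at scale $s$ and level $p$ is the following graph. Its nodes are the pairs $(b,F)$, where $b\in\mathcal B(\Lambda_n,s)$ and $F$ is a large $p$-cluster of $b$. Two nodes are adjacent if their clusters intersect. Levels $p$ and $q$ *have the same nerve* if inclusion of clusters, box by box, is an isomorphism.

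**Lemma 11.** *Let $100\le s\le n/400$, and suppose that $p$ and $q$ have the same nerve. With maxima over $b\in\mathcal B(\Lambda_n,s)$,*
$$D^w_p(\Lambda_n)\le C\big(1+D_q(\Lambda_n)\max M_q(b)\big)\max D_p^w(b),\tag{7}$$
$$M_q(\Lambda_n)\le C\max M_q(b)\,\max D_p(b)\sum_{b'\in\mathcal B(\Lambda_n,\lfloor n/100\rfloor)}M_p(b').\tag{8}$$

*Proof.* Each node $\nu$ has a box $b$, a $p$-cluster $F^p_\nu$ and a $q$-cluster $F^q_\nu$. Given a metric $m$, let $a_\nu$ be the $m$-diameter of $F_\nu^p$. Let $m_b$ be extremal for $M_q(b)$, and put $\tilde m=\sum_\nu a_\nu m_b\mathbf 1_{F^q_\nu}$. By bounded overlap,
$$\|\tilde m\|^2\le C\max M_q(b)\,\max D_p^w(b)\,\|m\|_w^2 .$$
Let $\gamma$ be a $q$-open path of diameter at least $s/4$. To each $x\in\gamma$ associate its cluster in $b_s(x)$. These clusters form a connected set of nodes, and each contains a large subpath of $\gamma$. Hence the union of the corresponding $p$-clusters is connected and has $m$-diameter at most $\tilde m(\gamma)$.

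For (8), take $w\equiv1$, and let $m$ be extremal for the $p$-open paths of diameter at least $n/200$. Then $\|m\|^2$ is at most the sum in (8). If $\gamma$ is large in $\Lambda_n$, the above union has diameter at least $n/100-2s\ge n/200$. So $\tilde m(\gamma)\ge1$.

For (7), let $u,v$ be in the same $p$-cluster. If this cluster lies in one grid box, there is nothing to prove. Otherwise, $u$ and $v$ belong to nodes in the same component of the nerve. The $q$-clusters of these nodes are then joined by a $q$-open path $\gamma$ with $\tilde m(\gamma)\le\sqrt{D_q(\Lambda_n)}\|\tilde m\|$. If $\gamma$ has diameter less than $s/4$, it lies in a single node. In either case, $u$ and $v$ are joined by a $p$-open path of $m$-length at most $\tilde m(\gamma)+3\max a_\nu$. ∎

*Proof of Proposition 7.* Put $\eta=\delta/10$ and $s=\lfloor n^{1-\eta}\rfloor$. We first check that any $p\le p'$ in $I_\delta(n)$ have the same nerve with probability $1-o(1)$.

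Two large $p$-clusters of a box $b$ merge before level $p'$ with probability at most $\int_p^{p'}\mathbb EZ_t(b)\,dt\le s^{-\delta+o(1)}$. Next, in each node at level $p'$, mark two sites at distance at least $s/100$. Also mark one site in each nonempty intersection of two nodes. The number of marks per box is $\prec1$. By Lemma 10, outside an event of probability $s^{-\delta/2+o(1)}$ per box, the marks of each node lie in a single $p$-cluster of its box.

There are $O(n^{2\eta})$ boxes, so with probability $1-o(1)$ neither failure occurs anywhere. Inclusion is then injective because nothing merges. It is onto and preserves adjacency because of the marks.

Suppose now that $D_p(\Lambda_n)\prec n^{\beta+a}$ and $M_p(\Lambda_n)\prec n^{-\beta+a}$ throughout $I_\delta(n)$. This is trivial for $a=4$. Apply (7) to the levels $(p,1/2)$ and (8) to the levels $(1/2,p)$, with unit weights. By Lemma 9, for every $\varepsilon>0$ and with probability $1-o(1)$,
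$$D_p(\Lambda_n)\le n^{\beta+\varepsilon}s^a,\qquad M_p(\Lambda_n)\le n^{-\beta+\varepsilon}s^a.$$
Since $X_p\le H_p\sqrt{D_p}$, Lemma 8 yields our assumption with $(1-\eta)a$ in place of $a$. Iterating proves the proposition in $I_\delta(n)$.

Finally, let $s,p,p'$ be as in the statement, and fix a small $\varepsilon$. If $s\le N^{2\varepsilon}$, the estimates hold trivially up to a factor $N^{C\varepsilon}$. Otherwise put $s'=\lfloor sN^{-\varepsilon}\rfloor$. For large $N$ we have $p,p'\in I_{\varepsilon/4}(s')$. Decomposing clusters along the grid of side $s'$, and using (6) for $M_p$, again gives the estimates up to a factor $N^{C\varepsilon}$. ∎

## 4. Proof of Theorem 1

By scaling, we assume $g=1$. The law of $1/w$ then also has $g=1$, and it has the same $\xi$. We let $\mu$ depend on $N$, with $\xi\le N$. The first two parts of the theorem reduce to the next two propositions.

**Proposition 12.** *There is a scale $n\prec\xi$ such that $\operatorname{cap}_{1/w}(0,n)\prec1$.*

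**Proposition 13.** *Suppose that $C\sigma$ and $C/\sigma$ are bounds for $w$ and $1/w$ at scale $s_1$, with $C$ as in Proposition 4. As $n/s_1\to\infty$, uniformly in $\mu$, we eventually have $\sigma/A\le\bar G_n\le A\sigma$, and $G_n/\bar G_n\to1$ in probability.*

*Proof of parts 1 and 2 of Theorem 1.* Fix $\varepsilon'>0$ and take $N=\max(N_0,\xi)$, with $N_0$ large in terms of $\varepsilon'$. Apply Proposition 12 to both $w$ and $1/w$, and use Lemma 5 to reach a common scale. Then $N^{\varepsilon'}$ is a bound for both at a scale at most $N^{\varepsilon'}\xi$. For $\varepsilon'$ small, Proposition 4 gives part 1 and a scale $s_1\le N^{C\varepsilon'}\xi$. Proposition 13 then gives part 2. ∎

We postpone Proposition 13 to Section 5. To prove Proposition 12, write $1/w_v=r(U_v)$ with $r$ nondecreasing, and set $r(0)=0$. Define
$$p_s=\max\big(0,\ \tfrac12-3\min(s,\xi)^{-3/4}\big).$$
The equation for $g$ controls $r$ on both sides of $1/2$.

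**Lemma 14.** *For all $s\ge1$, we have $r(p_s)\le\min(s/\xi,1)^\beta$. Moreover, there is $\ell\le16\xi$ such that $p^+=\frac12+\ell^{-3/4}<1$ and $r(p^+)\prec(\xi/\ell)^\beta$.*

*Proof.* The equation $g=1$ can be rewritten as
$$\int_0^{1/2}\frac{r^\alpha}{1+r^\alpha}=\int_{1/2}^1\frac1{1+r^\alpha}=:\kappa.\tag{9}$$
Put $\tau=\xi^{-3/4}$. Both integrands are at least $\frac12\min(r,1/r)^\alpha$. Also, either $r\le1$ on the first interval or $r\ge1$ on the second. Hence $\tau/4\le\kappa\le\tau$.

Let $s\le\xi$ and $p_s>0$. By monotonicity, the first integral shows that $y=r(p_s)^\alpha$ satisfies $y/(1+y)\le\frac13(s/\xi)^{3/4}$. So $y\le(s/\xi)^{3/4}$, which gives the first claim.

The second integral gives $\int_{\tau/8}^{1/2}r(\frac12+x)^{-\alpha}dx\ge\tau/8$. Therefore some $x\in(\tau/8,1/2)$ satisfies $x\,r(\frac12+x)^{-\alpha}\ge\tau/(8\log(4/\tau))$. Take $\ell=x^{-4/3}$. ∎

**Lemma 15.** *If $s\prec\xi$, $p\ge p_s$ and $|p-\frac12|\prec s^{-3/4}$, then*
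$$D^w_p(\Lambda_s)\prec(s/\xi)^\beta+r(p).$$

*Proof.* Two sites in the same $p$-cluster are joined using at most $J=J_{p_s,p}(\Lambda_s)\prec1$ sites of resistance at most $r(p)$, and at most $J+1$ paths that are $p_s$-open. By (1),
$$D^w_p(\Lambda_s)\prec D^w_{p_s}(\Lambda_s)+r(p).\tag{10}$$
It remains to prove that $D^w_{p_s}(\Lambda_s)\prec N^{4\eta}(s/\xi)^\beta$ for each fixed $\eta>0$. If $s\le N^{2\eta}$, this follows from the trivial bound $(s+1)^2r(p_s)$.

Otherwise put $s'=\lfloor sN^{-\eta}\rfloor$. Use (7) with both levels equal to $p_s$, then Proposition 7, and then (10) at scale $s'$. This gives
$$D^w_{p_s}(\Lambda_s)\prec(s/s')^\beta\Big(\max_{b\in\mathcal B(\Lambda_s,s')}D^w_{p_{s'}}(b)+(s/\xi)^\beta\Big).$$
The second term contributes at most $CN^{\beta\eta}(s/\xi)^\beta$. So the claim at $s'$ implies the claim at $s$, and at most $2/\eta$ such steps are needed. ∎

Lemma 15 lets us travel inside open clusters. We must also get through the closed clusters that separate them, and duality tells us where to do so.

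*Proof of Proposition 12.* Let $s_0$ be the least power of $2$ above $(\ell+L(p^+))\log^2N$. Let $n$ be the least power of $2$ above $2\max(s_0,\xi)$. By (P1), we have $\ell\le s_0\prec\ell$ and $\xi\le n\prec\xi$. Put $p=p_n$ and $\Lambda=[0,4n]\times[0,n]$. By (1) and Lemma 3, it suffices to prove that the left-right crossings of $\Lambda$ have resistance $R_w\prec1$.

*The closed potential.* By Proposition 7, the $p$-closed bottom-top crossings of $\Lambda$ have an admissible metric $m_0$ with $\|m_0\|^2\prec n^{-\beta}$. On the closed clusters of $\Lambda$ that join bottom to top, define $S_t$ as in (3), using $m_0$ and closed paths from the bottom. This set meets every closed bottom-top crossing. So there is a left-right crossing $\gamma_t$ made of $p$-open sites and sites of $S_t$.

Let $s\in[s_0,n]$ be a power of $2$. A box $b\in\mathcal B(\Lambda,s)$ is *hit* if $s=n$, or if $S_t$ meets a large closed cluster of $b$. Let $\pi_b$ be the measure of the set of $t\in(0,1)$ for which $b$ is hit. The values of $t$ for which $S_t$ meets a given closed cluster of $b$ lie in an interval no longer than its $m_0$-diameter. For $s<n$, Proposition 7 thus gives $\pi_b\prec s^{\beta/2}\|m_0\mathbf 1_b\|$. Hence, for every $s$,
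$$\sum_{b\in\mathcal B(\Lambda,s)}\pi_b^2\prec(s/n)^\beta.\tag{11}$$

*A crossing built from hit boxes.* The *useful* clusters of $b$ are its large $p^+$-clusters if $s=s_0$, and its large $p$-clusters if $s>s_0$. By (P1), outside an event of superpolynomially small probability, all horizontal and vertical strips of width $s_0/8$ in the boxes of side $s_0$ have lengthwise $p^+$-open crossings. Then every path of diameter at least $s_0/4$ in such a box meets one of its useful clusters.

Let $V_t$ be the union of the useful clusters of the hit boxes. We claim that $V_t$ meets every bottom-top path $\zeta$, and hence contains a left-right crossing. Take $x\in\zeta\cap\gamma_t$, and let $s$ be minimal such that $b_s(x)$ is hit.

- If $s=s_0$, then $\zeta$ has a subpath of diameter at least $s_0/4$ in $b_s(x)$, so it meets $V_t$.
- If $s>s_0$, then no site of $S_t$ is within distance $s/16$ of $x$. Indeed, such a site would lie in a large closed cluster of $b_{s/2}(x)$. So $\gamma_t$ is $p$-open within that distance, and $x$ lies in a useful cluster of $b_s(x)$.

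*Its length.* Given a metric $m$, let $a_b$ be the sum of the $m$-diameters of the useful clusters of $b$. Lemmas 14 and 15 give $D^w_p(b)\prec1$ at all our scales, and $D^w_{p^+}(b)\prec(n/s_0)^\beta$ at scale $s_0$. The number of useful clusters per box is $\prec1$. Thus, simultaneously for all $m$,
$$\sum_{b\in\mathcal B(\Lambda,s)}a_b^2\prec(n/s)^\beta\|m\|_w^2.\tag{12}$$
For every $t$, some left-right crossing has $m$-length at most $\sum_{b\text{ hit}}a_b$. Averaging over $t$, the shortest crossing has length at most $\sum_s\sum_b\pi_ba_b$. There are $O(\log N)$ scales, so (11), (12) and Cauchy–Schwarz show that this is $\prec\|m\|_w$. ∎

*Proof of part 3 of Theorem 1.* Take $N=\xi\to\infty$, $s=\lceil\xi^{1-\varepsilon/2}\rceil$ and $p=p_s$. At level $1/2$, the box $\Lambda_n$ has an open left-right crossing with probability $1/2$. At level $p$, this probability is $1/2-o(1)$. For $n\le\xi^{1/10}$, this holds because no site changes, with high probability. For larger $n$, we have $p\in I_{\varepsilon/4}(n)$, and we apply Lemma 10 to the endpoints of a critical crossing.

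Lemmas 14 and 15 give $D_p^w(\Lambda_n)\prec\xi^{-\varepsilon\beta/2}\le\xi^{-3\varepsilon/8}$. So the crossing modulus is at least $\xi^{\varepsilon/3}$ with probability at least $1/2-o(1)$. The same argument for $1/w$, together with Lemma 3, shows that it is at most $\xi^{-\varepsilon/3}$ with probability at least $1/2-o(1)$. We conclude by (2) and part 1. ∎

*Proof of Corollary 2.* We drop the normalization $g=1$. If $w\in[1,\Pi]$, then $g\in[1,\Pi]$, and the two sides of (9) give $\kappa\ge\frac14(g/\Pi)^\alpha$ and $\kappa\ge\frac14g^{-\alpha}$. Hence $\xi^{-3/4}\ge\frac14\Pi^{-\alpha/2}$, that is, $\xi\le C\Pi^{1/(2\beta)}$. For the uniform law on $\{1,\Pi\}$, we have $g=\sqrt\Pi$ and $\xi=\Pi^{1/(2\beta)}$. This proves (a).

For (b), let $f$ be the density of $V$. Evaluate the expectation that defines $g$ at $e^{-bv_0-x}$, and multiply it by $b$. Since $\mathbb E[\operatorname{sign}(V-v_0)]=0$, the result converges to
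$$f(v_0)\int_{\mathbb R}\Big(\tanh\frac{\alpha(x-y)}2+\operatorname{sign}y\Big)dy=2f(v_0)x .$$
By monotonicity, $g\sim e^{-bv_0}$. The same change of variables gives $b\,\xi^{-3/4}\to2f(v_0)/\alpha$, and Theorem 1 applies. ∎

## 5. Concentration of the crossing conductance

It remains to prove Proposition 13. The bound for $1/w$ will control the oscillation of the potential, and the bound for $w$ will provide cutoff functions.

*Proof of Proposition 13.* Put $s=\lfloor\sqrt{ns_1}\rfloor$. Let $E$ be the event that $\sigma/A\le G_n\le A\sigma$ and that
$$\operatorname{cap}_w(x,4^is)\le A\sigma,\qquad\operatorname{cap}_{1/w}(x,4^is)\le A/\sigma$$
for all $x\in s\mathbb Z^2\cap\Lambda_n$ and all $i\ge1$ with $4^is\le n/10$. For a large absolute $A$, Lemma 5 and (4) give $(n/s)^2\,\mathbb P(E^c)\to0$. This proves the claim on $\bar G_n$. We now work on $E$.

Let $\varphi$ be the potential in $\Lambda_n$ with values $0$ on the left side and $1$ on the right side. Let $o_x$ be its oscillation on $Q_x=\{v\in\Lambda_n:|v-x|\le9s\}$.

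Let $t\in(0,1)$ not be a value of $\varphi$. By the maximum principle, $\{\varphi<t\}$ and $\{\varphi>t\}$ are connected. The edges between them are therefore dual to a single top-bottom path. For each edge $e$, fix an endpoint $e^-$ of smaller weight. Since faces are triangles, the sites $e^-$ along this cut form a connected set of diameter $n$.

For a set of $t$ of measure $o_x$, this connected set meets $Q_x$. It then crosses each of our annuli $A(x,4^is)$ with $i\ge2$. If $m$ is extremal for $\operatorname{cap}_{1/w}(x,4^is)$, integrating in $t$ and applying Cauchy–Schwarz gives
$$o_x^2\le\Big(\sum_e|\nabla\varphi(e)|\,m(e^-)\Big)^2\le\frac C\sigma\sum_{e:\,e^-\in A(x,4^is)}w_{e^-}|\nabla\varphi(e)|^2 .$$
The last sum, taken over all edges, is at most $G_n\le A\sigma$. Summing over $i$, and separately over $x$ with $i=2$, we obtain
$$\max_xo_x^2\le C/\log(n/s),\qquad\sum_xo_x^2\le C.\tag{13}$$

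Let $G_n^x$ be the conductance after resampling the weights in $x+[0,s)^2$. By (2), there is a function $\chi$ with values in $[0,1]$ and energy at most $C\sigma$, equal to $0$ in the hole of $A(x,4s)$ and to $1$ outside that annulus. Let $h$ be a value of $\varphi$ on $Q_x$. We take $h=0$ if $Q_x$ meets the left side, and $h=1$ if it meets the right side.

On $Q_x$, truncate $\varphi$ to the interval $[h-o_x\chi,\,h+o_x\chi]$. The new function has the correct boundary values and equals $\varphi$ beyond distance $8s$ from $x$. It is constant across all edges affected by the resampling, and its gradient is at most $\max(|\nabla\varphi|,o_x|\nabla\chi|)$. Hence $G_n^x\le G_n+C\sigma o_x^2$.

The one-sided Efron–Stein inequality and (13) now give
$$\operatorname{Var}\big(\min(G_n/\sigma,A)\big)\le C\,\mathbb E\Big[\mathbf 1_E\sum_xo_x^4\Big]+C(n/s)^2\,\mathbb P(E^c)\longrightarrow0 .$$
Since $G_n/\sigma\in[1/A,A]$ on $E$, the proposition follows. ∎

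## 6. Perspectives

We have shown that $G_n$ concentrates beyond the scale $\xi^{1+o(1)}$, around a value within an absolute factor of $\sigma$. We have not shown that $\bar G_n/\sigma\to1$ uniformly in this regime, although we expect it.

Sections 2 and 5 use no percolation exponent. Section 3 relies on the four-arm and resistance exponents, which is why we work on the triangular lattice. For dependent media, we do not know whether the exponent $1/(2\beta)$ can be exceeded.

Finally, one may ask whether $\sigma/g$ and $n_*/\xi$ are bounded above and below by absolute constants. A first step would be to remove the $o(1)$ in (P3).

## References

- [AB] M. Aizenman, A. Burchard. Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99 (1999).
- [AHL] V. Ambegaokar, B. Halperin, J. Langer. Hopping conductivity in disordered systems. *Phys. Rev. B* 4 (1971).
- [AK] S. Armstrong, T. Kuusi. Renormalization group and elliptic homogenization in high contrast. *Invent. Math.* 242 (2025).
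- [AKL] S. Armstrong, T. Kuusi, A. Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647.
- [BDG] M. Biskup, J. Ding, S. Goswami. Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field. *Comm. Math. Phys.* 373 (2020).
- [BL] T. Budzinski, T. Lehéricy. Recurrence of the Uniform Infinite Half-Plane Map via duality of resistances. arXiv:1912.08790.
- [DMMY] I. Đanković, M. Markering, J. Miller, Y. Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122.
- [Du] R. Duffin. The extremal length of a network. *J. Math. Anal. Appl.* 5 (1962).
- [Dy] A. Dykhne. Conductivity of a two-dimensional two-phase system. *Sov. Phys. JETP* 32 (1971).
- [ES] A. Efros, B. Shklovskii. Critical behaviour of conductivity and dielectric constant near the metal–non-metal transition threshold. *Phys. Status Solidi B* 76 (1976).
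- [GK] K. Golden, S. Kozlov. Critical path analysis of transport in highly disordered random media. In *Homogenization*, World Scientific (1999).
- [GPS] C. Garban, G. Pete, O. Schramm. The scaling limits of near-critical and dynamical percolation. *J. Eur. Math. Soc.* 20 (2018).
- [Ke] H. Kesten. Scaling relations for 2D-percolation. *Comm. Math. Phys.* 109 (1987).
- [Ko] S. Kozlov. Averaging of difference schemes. *Math. USSR Sb.* 57 (1987).
- [Kü] R. Künnemann. The diffusion limit for reversible jump processes on $\mathbb Z^d$ with ergodic random bond conductivities. *Comm. Math. Phys.* 90 (1983).
- [LD] P. Le Doussal. Permeability versus conductivity for porous media with wide distribution of pore sizes. *Phys. Rev. B* 39 (1989).
- [Mc] D. McLachlan. An equation for the conductivity of binary mixtures with anisotropic grain structures. *J. Phys. C* 20 (1987).
- [No] P. Nolin. Near-critical percolation in two dimensions. *Electron. J. Probab.* 13 (2008).
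- [Sc] O. Schramm. Square tilings with prescribed combinatorics. *Israel J. Math.* 84 (1993).
- [SE] B. Shklovskii, A. Efros. *Electronic Properties of Doped Semiconductors*. Springer (1984).
- [St] J. Straley. Critical phenomena in resistor networks. *J. Phys. C* 9 (1976).
- [SW] S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).
- [We] W. Werner. Lectures on two-dimensional critical percolation. *IAS/Park City Math. Ser.* 16 (2009).
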